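\documentclass[12pt,leqno,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\pol}{\operatorname{pol}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
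\newcommand{\h}{\hbar}
\newcommand{\tG}{\widetilde G}

\begin{document}

\title[Polar degree and the singular locus]
{Polar degree and the dimension of the singular locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14E07, 14J70, 32S25, 14F10, 14F18}
\keywords{polar degree, homaloidal hypersurfaces, non-isolated singularities, $V$-filtration, stationary phase.}

\begin{abstract}
We prove that a hypersurface of degree $d$ in $\bP^n$, with non-zero Hessian and singular locus of dimension $s\ge 0$, has polar degree at least $c_nd^{\,n-2s-1}$. The exponent is optimal whenever it is non-negative. This extends Huh's finiteness conjecture from isolated singularities to the range $n\ge 2s+2$, beyond which it fails. We also show that every homaloidal hypersurface has multiplicity at least $c_nd$ along a subvariety of dimension $\lfloor n/2\rfloor$, and that the inverse of its gradient map has degree at most $C_nd^{\lfloor n/2\rfloor}$.
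\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\bC[x_0,\dots,x_n]$ be a form of degree $d\ge2$, where $n\ge 2$, and let $V\subset\bP^n$ be its divisor. The \emph{polar degree} $\pol(V)$ is the degree of the rational map
\begin{equation}\label{eq:grad}
\grad f:\bP^n\dashrightarrow\check\bP^n .
\end{equation}
It is positive exactly when the Hessian of $f$ is not identically zero. One calls $V$ \emph{homaloidal} if $\pol(V)=1$, that is, if \eqref{eq:grad} is a Cremona transformation.

Much of the work on this invariant concerns one question: does a small polar degree force $d$ to be small? Dolgachev \cite{Do} showed that reduced homaloidal plane curves have degree at most 3, and Shin \cite{Sh} that a reduced plane curve which is not a cone has $\pol(V)\ge\lfloor d/2\rfloor$. For $n\ge3$ the answer is negative in general, since Ciliberto, Russo and Simis \cite{CRS} found irreducible homaloidal hypersurfaces of arbitrarily large degree. Their singularities are not isolated. Huh \cite{Huh} proved that this is unavoidable, as Dimca and Papadima \cite{DP} had predicted, and he conjectured a finiteness statement for every value of the polar degree. This was established by Siersma, Steenbrink and Tib\u ar:

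\medskip
\noindent\textbf{Theorem} \cite{SST}.
\emph{For each $k\ge2$ there are only finitely many pairs $(n,d)$, with $n\ge2$ and $d\ge3$, such that $\bP^n$ contains a hypersurface of degree $d$ with isolated singularities and polar degree $k$.}

\medskip
For fixed $n$, their estimate gives a lower bound for $\pol(V)$ of order $d^{\,n/(n+1)}$. The proof starts from Huh's lower bound by the sectional Milnor number of a singular point. Siersma and Tib\u ar \cite{ST1} extended that bound to arbitrary hypersurfaces, by splitting $\pol(V)$ into non-negative numbers of local vanishing cycles; see also \cite{ST2} for curves of singularities. The resulting bounds are local and do not involve $d$. They leave open how large the singular locus may be before the polar degree loses control of the degree.

\bigskip
We answer this question. If $\pol(V)>0$ and $\dim\Sing V\le s$, where $s\ge0$, then Theorem \ref{t:main} gives
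\begin{equation}\label{eq:main}
\pol(V)\ \ge\ (n+2)^{-3n}\,d^{\,n-2s-1}.
\end{equation}
The exponent is optimal: for all $n\ge2s+1$ and $d\ge3$ there are such hypersurfaces with $\pol(V)=(d-1)^{n-2s-1}$. We deduce in Theorem \ref{t:finite} that, for every $s$, the above finiteness theorem holds in the range
\[
n\ge 2s+2 .
\]
For $3\le n\le 2s+1$ there are homaloidal hypersurfaces of every degree $d\ge 3$ with $\dim\Sing V\le s$.

Our results also constrain all polar Cremona transformations, with no hypothesis on the singularities. An arbitrary Cremona transformation given by forms of degree $d-1$ can have a single base point \cite[Example 18]{Huh}, and the sharp bound for the degree of its inverse is $(d-1)^{n-1}$, see \cite{BCW}. If it is a gradient map, then:
\begin{itemize}
\item $V$ has multiplicity at least $(n+2)^{-3n}d$ along a subvariety of dimension $\lfloor n/2\rfloor$ (Corollary \ref{c:noether});
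\item the inverse has degree at most $C_nd^{\lfloor n/2\rfloor}$, where $C_n$ depends only on $n$ (Corollary \ref{c:inverse}).
\end{itemize}
The dimension in the first statement is optimal for all $n\ge3$, and the exponent in the second is optimal for all odd $n$. We make no such claim for the constants. In particular \eqref{eq:main} has no content unless $d$ is large compared with $n$; for fixed $d$ and $s$ we obtain only linear growth in $n$.

\smallskip
The proof does not use slicing. For a polynomial $u$, consider the stationary phase expansions of the integrals
\[
\int u(x)\,e^{(f(x)-y\cdot x)/\h}\,dx
\]
at the critical points of the phase. Up to roots of unity there are $\pol(V)$ of these. Suppose that $u$ lies in a suitable multiplier ideal of $f$. We show, by means of the $V$-filtration (\S\ref{s:V}), that the leading terms of the expansions have bounded degree in $\h$. They also satisfy a differential equation, which expresses that $u$ does not depend on $\h$. Together these two facts confine their frequencies to the directions of the lines along which $f$ is constant (\S\ref{s:fourier}). For large $d$ such lines point towards $\Sing V$, and their directions form a cone of dimension at most $s$ (\S\ref{s:lines}). The space of such $u$ therefore has dimension $O(\pol(V)\,d^{\,s})$. Restricting to a linear space which misses $\Sing V$ shows that this dimension has order at least $d^{\,n-s-1}$, and \eqref{eq:main} follows.

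Formal stationary phase was applied to homaloidal polynomials by Etingof, Kazhdan and Polishchuk \cite{EKP}, who compared the degree of the gradient map with the rank of a Fourier transform. The Hodge theoretic input that we need is due to Saito \cite{Sa1,Sa2}, Budur and Saito \cite{BS}, and Schnell and Yang \cite{SY}. Characteristic zero is essential, since in positive characteristic there are homaloidal plane curves of unbounded degree \cite{Bi}.

\section{Lines which meet the hypersurface at a single point}\label{s:lines}

Throughout the paper we assume that $k:=\pol(V)>0$, and we put $N:=n+1$ and $S:=\bC[x_0,\dots,x_n]$. The form $f$ need not be reduced. Multiplicities of $V$ are those of $f$, and $\Sing V$ is the set of points of multiplicity greater than 1.

Write $f(x+t\xi)=\sum_{i\ge0}t^iF_i(x,\xi)$, so that $F_i$ is a form of degree $i$ in $\xi$.

\begin{definition}
Let $Z\subset\bC^N\times\bC^N$ be the set $\{F_1=\dots=F_N=0\}$, and let $Z_p$ be the cone $\{\xi\mid(p,\xi)\in Z\}$. We denote by $\ell$ the dimension of $Z_p$ for general $p\in\bC^N$.
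\end{definition}

Part (a) of the next lemma is a variant of the fact that a line with high contact at a general point of a variety lies on it, see \cite{Lan}.

\begin{lemma}\label{l:lines}
Let $p\in\bC^N$ be general, and let $0\ne\xi\in Z_p$. Then:
\begin{enumerate}
\item[(a)] $f(p+t\xi)=f(p)$ for all $t$;
\item[(b)] for each multi-index $I$, the polynomial $(\partial^If)(p+t\xi)$ has degree at most $(n-1)|I|$ in $t$;
\item[(c)] $V$ has multiplicity at least $d/n$ at $[\xi]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z'\ne\{\xi=0\}$ be a component of $Z$ which dominates the first factor. The three conclusions are closed conditions, so it suffices to prove them at a general point $(p,\xi)$ of $Z'$. Through such a point there is a holomorphic local section $x\mapsto(x,\xi(x))$ of $Z'$.

(a) Write $(\nabla f)(p+t\xi)=\sum_it^ig_i$. At $(p,\xi)$ we have
\[
\nabla_xF_i=g_i,\qquad\nabla_\xi F_i=g_{i-1},\qquad g_{i-1}\cdot\xi=iF_i .
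\]
Suppose that $F_1,\dots,F_m$ vanish on $Z'$, where $m\ge N$. Differentiating $F_i(x,\xi(x))=0$ gives $g_i=-Bg_{i-1}$ for $1\le i\le m$, where $B$ is the transposed Jacobian matrix of $\xi(x)$ at $p$. By the Cayley--Hamilton theorem, $g_m=(-B)^mg_0$ is a linear combination of $g_0,\dots,g_{N-1}$. These annihilate $\xi$, hence $(m+1)F_{m+1}(p,\xi)=g_m\cdot\xi=0$. By induction, all $F_i$ with $i\ge1$ vanish on $Z'$.

(b) Parametrize an affine hyperplane through $p$, transversal to $\xi$, by $x(\sigma)$, with $\sigma\in\bC^n$ and $x(0)=p$. For small $\sigma$ and all $t\in\bC$ put
\begin{equation}\label{eq:gamma}
\gamma(\sigma,t):=x(\sigma)+t\,\xi(x(\sigma)).
\end{equation}
The Jacobian matrix of $\gamma$ is invertible at $(0,0)$. Its first $n$ columns have degree at most 1 in $t$, and the last one does not depend on $t$. By Cramer's rule,
\[
\partial/\partial x_j=\sum_ia_{ij}\,\partial/\partial\sigma_i+b_j\,\partial/\partial t,
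\]
where $a_{ij}$ and $b_j$ are rational in $t$, of degrees at most $n-1$ and $n$ respectively. Here the degree is that of the numerator minus that of the denominator. Thus each $\partial/\partial x_j$ raises the degree in $t$ by at most $n-1$. Since $f\circ\gamma$ does not depend on $t$, the degree of $(\partial^If)\circ\gamma$ in $t$ is at most $(n-1)|I|$.

(c) The coefficient of $t^{d-|I|}$ in $(\partial^If)(p+t\xi)$ is $(\partial^If)(\xi)$. By (b), it vanishes when $n|I|<d$.
\end{proof}

By (a), the non-zero vectors of $Z_p$ correspond to the lines through $[p]$ which meet $V$ at a single point.

\begin{corollary}\label{c:ell}
Let $s\ge0$, and suppose that the points of $V$ of multiplicity greater than $\mu$ form a set of dimension at most $s$. If $d>n\mu$, then $\ell\le s$.
\end{corollary}

\begin{proof}
Let $\Sigma\subset\bC^N$ be the cone over this set, including the origin. By Lemma \ref{l:lines}(c), each dominating component of $Z$ lies in $\bC^N\times\Sigma$. Hence $\ell\le s+1$. If equality holds, then one of these components is $\bC^N\times\Sigma'$, for a component $\Sigma'\ne\{0\}$ of $\Sigma$. Then $\xi\cdot\nabla f$ vanishes identically for $\xi\in\Sigma'$, which contradicts $k>0$.
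\end{proof}

\section{The microlocal $V$-filtration of a form}\label{s:V}

\subsection{The results that we use.}
Put $G:=S[\h]\subset\tG:=S[\h,\h^{-1}]$, and consider the operators
\[
Y_i:=\h\,\partial_i+\partial_if,\qquad\vartheta:=\h\,\partial_\h-f/\h .
\]
The $Y_i$ commute with each other and with $\h$, and $[Y_i,x_j]=\h\delta_{ij}$. Setting $\h=-\partial_t^{-1}$ identifies $\tG$ with Saito's module $\widetilde{\mathcal B}_f$. Under this identification $\partial_{x_i}$ acts as $\h^{-1}Y_i$, and $\partial_tt$ acts as $\vartheta$.

We denote by $\cV^\beta\subset\tG$ the microlocal $V$-filtration, and by $I^\beta(f)\subset S$ the image of $\cV^\beta\cap G$ in $G/\h G=S$. These objects are defined for any non-constant polynomial, and they have the following properties.

\begin{itemize}
\item[(V1)] \cite[\S2]{Sa1}, \cite[\S1.3]{Sa2}. The $\cV^\beta$ form an exhaustive decreasing filtration by $S$-submodules, indexed discretely by $\bQ$. One has $\h\cV^\beta=\cV^{\beta+1}$ and $Y_i\cV^\beta\subset\cV^{\beta+1}$. The operator $\vartheta$ preserves $\cV^\beta$, and $\vartheta-\beta$ is nilpotent on $\cV^\beta/\cV^{>\beta}$.

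\item[(V2)] \cite[Theorem 0.1]{BS}. For $0\le\alpha<1$, the multiplier ideal $\cJ(f^\alpha)\subset S$ is contained in $\cV^\alpha$. In particular $S\subset\cV^0$.

\item[(V3)] (Restriction theorem, \cite{SY}.) If $g$ is a polynomial and $H$ is a hyperplane on which $g$ is not constant, then $I^\beta(g|_H)\subset I^\beta(g)|_H$. Equality holds if $H$ is transversal to a Whitney stratification of $\{g=0\}$, see also \cite[(1.3.11)]{Sa2}. In the notation of \cite{SY}, $I^{j-\alpha}=\mathcal I_{j,\alpha}$ for $-1\le\alpha<0$.

\item[(V4)] \cite[\S2.2]{Sa2}. If $g$ is a form of degree $d$ in $m$ variables with an isolated singularity, then
\[
I^\beta(g)=\sum_{i\ge0}(\partial g)^i\cdot(x)^{\lceil d(\beta-i)\rceil-m}.
\]
Here $(\partial g)$ is the Jacobian ideal, $(x)$ is the ideal of the origin, and non-positive powers are the unit ideal.
\end{itemize}

\subsection{The level filtration.}
We grade $\tG$ by $\deg x_i=1$ and $\deg\h=d$, so that $Y_i$ has degree $d-1$. By Euler's formula, the grading operator is
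\[
D:=\sum_ix_i\partial_i+d\,\h\partial_\h=\h^{-1}\sum_ix_iY_i+d\,\vartheta .
\]
It preserves $\cV^\beta$, which is therefore a graded subspace.

\begin{definition}
The \emph{level filtration} of $\tG$ is the increasing filtration
\[
L_\kappa:=\bigoplus_{a\in\bZ}\tG_a\cap\cV^{(a-\kappa)/(d-1)},\qquad\kappa\in\bQ .
\]
\end{definition}

It is exhaustive and discrete, and (V1) gives
\begin{equation}\label{eq:levels}
Y_iL_\kappa\subset L_\kappa,\qquad x_iL_\kappa\subset L_{\kappa+1},\qquad\h L_\kappa=L_{\kappa+1}.
\end{equation}
The following bound depends only on the number of variables. Its proof is a semicontinuity argument of the kind used for the non-triviality criteria of \cite{SY}.

\begin{lemma}\label{l:order}
If $i>\kappa+N$, then $L_\kappa\cap\h^iG=0$.
\end{lemma}

\begin{proof}
We first show that $I^\beta(f)\subset(x)^q$, where $q:=\lceil(d-1)\beta\rceil-N$. Let $g(x,z):=f+z(x_0^d+\dots+x_n^d)$. For general $z_0$, the form $g(\cdot,z_0)$ has an isolated singularity. For all $j\ge0$ we have
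\[
(d-1)j+\max\{0,\ d(\beta-j)-N\}\ge(d-1)\beta-N .
\]
By (V3) and (V4), it follows that $I^\beta(g)|_{z=z_0}\subset(x)^q$ for general $z_0$. Hence $I^\beta(g)\subset(x)^q$, and (V3) at $z=0$ proves the claim.

Now let $w\in L_\kappa$ be non-zero and homogeneous of degree $a$. Write $w=\h^iw'$ with $w'\in G\setminus\h G$, and put $\beta=(a-\kappa)/(d-1)$. The class of $w'$ in $S$ is a non-zero element of $I^{\beta-i}(f)$ of degree $a-di$. So $a-di\ge(d-1)(\beta-i)-N$, which means $i\le\kappa+N$.
\end{proof}

We shall also use the operator
\[
\cE:=\h^2\partial_\h-f+\sum_ix_iY_i .
\]
We have $[\h^2\partial_\h-f,Y_j]=\h Y_j$ and $[\sum_ix_iY_i,Y_j]=-\h Y_j$. So $\cE$ commutes with all $Y_j$, and $[\cE,\h]=\h^2$. Euler's formula gives
\begin{equation}\label{eq:euler}
\cE=\h\bigl(D-(d-1)\vartheta\bigr),\qquad\h D=d\,\cE-(d-1)\sum_ix_iY_i .
\end{equation}

\section{The formal Fourier transform, and a dimension estimate}\label{s:fourier}

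The aim of this section is Theorem \ref{t:key}, from which our bounds in terms of $d$ will follow.

We regard $G$ as a module over the polynomial ring $A:=\bC[Y_0,\dots,Y_n]$. On $G/\h G=S$ this is the module structure given by the map $\nabla f:\bC^N\to\bC^N$. Let $y\in\bC^N$ be a general point. The map $\nabla f$ is finite and \'etale over a neighbourhood of $y$. The fibre $P:=(\nabla f)^{-1}(y)$ consists of the $(d-1)k$ points $\zeta p_j$, where $\zeta^{d-1}=1$ and where $p_1,\dots,p_k$ have distinct images in $\bP^n$.

\subsection{Expansion at a critical point.}
For $p\in P$ let $\widehat G_p:=\bC[[x-p,\h]]$. Give weight 1 to $x_i-p_i$ and weight 2 to $\h$. Each operator $Y_i-y_i$ raises the weighted order by at least 1. So there is a well-defined $\bC[[\h]]$-linear map
\[
\bC[[\eta_0,\dots,\eta_n,\h]]\to\widehat G_p,\qquad c(\eta,\h)\mapsto c(Y-y,\h)\cdot1 .
\]
Modulo $\h$ it is the pull-back by the local isomorphism $\nabla f-y$. Both sides are $\h$-adically complete and have no $\h$-torsion, so the map is bijective. We denote its inverse by $\Phi_p$. One may think of $\Phi_p(w)$ as the expansion at $p$ of $\int w\,e^{(f-(y+\eta)\cdot x)/\h}dx$, divided by the expansion for $w=1$.

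We have $\Phi_p(w)(0,0)=w(p,0)$. By the commutation relations, $\Phi_p$ transforms our operators as follows:
\begin{equation}\label{eq:transform}
Y_i\mapsto y_i+\eta_i,\qquad x_i\mapsto-\h\,\partial_{\eta_i}+\Phi_p(x_i),\qquad\cE\mapsto\h^2\partial_\h+\Phi_p(\cE1).
\end{equation}

If $\zeta^{d-1}=1$, the substitution $(x,\h)\mapsto(\zeta x,\zeta\h)$ commutes with the $Y_i$. Therefore $\Phi_{\zeta p}(u)(\eta,\zeta\h)=\zeta^a\Phi_p(u)(\eta,\h)$ for $u\in G_a$. In particular $\Phi_{\zeta p}(u)$ and $\Phi_p(u)$ contain the same monomials. We put
\[
\Phi(u):=\bigl(\Phi_{p_1}(u),\dots,\Phi_{p_k}(u)\bigr).
\]
By the \emph{initial form} of a series in $(\eta,\h)$, or of a tuple of such series, we mean its homogeneous part of lowest ordinary degree. Here $\h$ counts with degree 1, like the $\eta_i$.

\begin{lemma}\label{l:equations}
Let $0\ne u\in G_a$ have degree less than $e$ in $\h$. Then the initial form $c$ of $\Phi_p(u)$ has degree at most $a$, and
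\[
F_1(p,\partial_\eta)\,c=0,\qquad\bigl(f(p-\h\partial_\eta)-f(p)\bigr)^ec=0 .
\]
\end{lemma}

\begin{proof}
The weighted order of $u$ at $p$ is at least $\deg c$. It is at most $a$, because the monomials $x^I\h^l$ of $u$ satisfy $|I|+2l\le|I|+dl=a$.

Let $\fm:=(\eta,\h)$. The operators in \eqref{eq:transform} preserve the $\fm$-adic filtration. Since $\cE1=(d-1)f$, the operators which they induce on the associated graded ring $\bC[\eta,\h]$ are
\[
Y_i:\ y_i,\qquad x_i:\ p_i-\h\partial_{\eta_i},\qquad\cE:\ (d-1)f(p).
\]
Multiplication by $\h$ raises the filtration, and so induces zero. We have $p\cdot y=d\,f(p)$ and $y\cdot\xi=F_1(p,\xi)$. Hence, by \eqref{eq:euler}, the operator $\h D-a\h$ induces $(d-1)\h F_1(p,\partial_\eta)$. It kills $u$, and this gives the first equation.

In the same way, $E:=\h^2\partial_\h=\cE+f-\sum_ix_iY_i$ induces
\[
f(p-\h\partial_\eta)-f(p)+\h F_1(p,\partial_\eta).
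\]
Now $u$ is killed by $\h^{2e}\partial_\h^e=(E-2(e-1)\h)\cdots(E-2\h)E$. In view of the first equation, this gives the second.
\end{proof}

\subsection{Bounding the degree in $\h$.}
From now on $U$ is a linear subspace of $G_a\cap L_\kappa$, where $\kappa\ge0$, and $J:=\lfloor\kappa\rfloor+N$.

\begin{lemma}\label{l:hdegree}
If $y$ is general with respect to $U$, then for every non-zero $u\in U$ the initial form of $\Phi(u)$ has degree at most $J$ in $\h$.
\end{lemma}

\begin{proof}
The finitely generated $A$-module $M:=A\cdot U$ lies in $G\cap L_\kappa$, by \eqref{eq:levels}. By Lemma \ref{l:order} it embeds in $Q:=G/\h^{J+1}G$, which is an iterated extension of $J+1$ copies of $S$. After inverting a non-zero element of $A$, the modules $Q$ and $Q/M$ become free of finite rank. We choose $y$ where this element does not vanish. If $\fn\subset A$ is the ideal of $y$, then $M_\fn$ is a direct summand of $Q_\fn$, and so
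\begin{equation}\label{eq:split}
M_\fn\cap\fn^mQ_\fn=\fn^mM_\fn\qquad\text{for all }m .
\end{equation}
The $\fn$-adic completion of $Q$ maps isomorphically onto $\bigoplus_{p\in P}\widehat G_p/\h^{J+1}\widehat G_p$. Indeed, the completion of each of the $J+1$ copies of $S$ is $\bigoplus_{p\in P}\bC[[x-p]]$.

Among the monomials $\eta^I\h^l$ with $l\le J$ which occur in $\Phi(u)$, let $m$ be the least value of $|I|$. Such monomials exist, since $u$ is non-zero in $Q_\fn$. The $\Phi_p(u)$ with $p\in P$ contain no monomials other than those of $\Phi(u)$, hence $u\in\fn^mQ_\fn$. By \eqref{eq:split} we get $bu\in\fn^mM$ for some $b\in A$ with $b(y)\ne0$. Applying $\Phi_p$ and \eqref{eq:transform}, we see that \emph{every} monomial of $\Phi(u)$ has degree at least $m$ in $\eta$. One of them has total degree at most $m+J$. Those of lowest total degree therefore have degree at most $J$ in $\h$.
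\end{proof}

\begin{theorem}\label{t:key}
Suppose in addition that the elements of $U$ have degree less than $e$ in $\h$. Then
\[
\dim U\ \le\ k\,(J+1)\,\bigl(N(e+J)\bigr)^{n-\ell}\binom{a+\ell}{\ell}.
\]
\end{theorem}

\begin{proof}
Choose $y$ so that Lemma \ref{l:hdegree} holds and $\dim Z_p=\ell$ for all $p\in P$. Since $\Phi$ is injective, the initial forms of the elements of $\Phi(U)$ span a space of dimension $\dim U$. Let $c$ be the component at $p\in\{p_1,\dots,p_k\}$ of such an initial form. It is either zero or the initial form of $\Phi_p(u)$, so it satisfies the equations of Lemma \ref{l:equations}. By Lemma \ref{l:hdegree} we may write
\[
c=\sum_{l=0}^J\h^lc_l(\eta),\qquad\deg c_l\le a .
\]
It suffices to show that all the $c_l$ lie in a space which depends only on $p$ and has dimension at most $(N\nu)^{n-\ell}\binom{a+\ell}\ell$, where $\nu:=e+J$.

Put $\Psi(\h):=f(p-\h\partial_\eta)-f(p)$, an operator with constant coefficients in $\eta$. We start from $\Psi^ec=0$. Differentiating with respect to $\h$ and multiplying by $\Psi$, we get inductively $\Psi^{e+i}\,\partial_\h^ic=0$. For any $t\in\bC$, the values at $\h=t$ of $c,\partial_\h c,\dots,\partial_\h^Jc$ span the same space as $c_0,\dots,c_J$. Hence
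\[
\Psi(t)^\nu c_l=0\qquad\text{for all }t\in\bC\text{ and all }l .
\]

Let $\fa\subset\bC[\xi]$ be the ideal generated by $F_1(p,\xi)$ and by the coefficients of $t^i$, for $i\le N\nu$, in $\bigl(\sum_{j\ge1}t^jF_j(p,\xi)\bigr)^\nu$. We have shown that $\fa$ kills $c_l$ when $\xi$ acts as $\partial_\eta$. The coefficient of $t^i$ is a form of degree $i$. If $\xi\notin Z_p$, and $j\le N$ is the first index with $F_j(p,\xi)\ne0$, then the coefficient of $t^{j\nu}$ does not vanish at $\xi$. So the zero set of $\fa$ lies in $Z_p$.

It follows that $\fa$ contains a regular sequence made of the linear form $F_1(p,\xi)$ and $n-\ell$ forms of degree $N\nu$. The quotient by this sequence is a free graded module of rank $(N\nu)^{n-\ell}$ over a polynomial ring in $\ell$ linear forms. Its part of degree at most $a$ thus has dimension at most $(N\nu)^{n-\ell}\binom{a+\ell}\ell$. By duality, the same bound holds for the space of polynomials of degree at most $a$ which are killed by $\fa$.
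\end{proof}

\section{The multidegrees of the gradient map}\label{s:multi}

Let $\Gamma\subset\bP^n\times\check\bP^n$ be the closure of the graph of $\grad f$, and let $H,H'$ be the two hyperplane classes. The \emph{multidegrees} are the numbers $d_i:=H^{n-i}H'^{\,i}\cdot\Gamma$. One has $d_n=k$, and $d_1=d-1$ if $V$ is reduced. If $V$ is homaloidal, then $d_{n-1}$ is the degree of the forms which define $(\grad f)^{-1}$. We put $C_n:=(n+1)!\,(2n+2)^n$.

\begin{theorem}\label{t:multi}
For all $i$ one has $d_i\le C_n\min\bigl\{\pol(V)\,d^{\,\ell},\ d^{\,n-\ell}\bigr\}$.
\end{theorem}

\begin{proof}
We bound the degree $\deg\Gamma=\sum_i\binom nid_i$ of $\Gamma$ in the Segre embedding. The part of degree $j$ of its homogeneous coordinate ring is the span $R_j\subset S_{dj}$ of the products $x^I(\nabla f)^{I'}$ with $|I|=|I'|=j$. Thus $\dim R_j\sim\deg\Gamma\cdot j^n/n!$ as $j\to\infty$.

\smallskip
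\emph{The first bound.} Let $U_j$ be the span of the elements
\[
\h^{j-i}\,x^IY^{I'}\cdot1,\qquad 0\le i\le j,\quad|I|=|I'|=i .
\]
They have degree at most $j$ in $\h$. Since $1\in L_0$, they lie in $G_{dj}\cap L_j$ by \eqref{eq:levels}. The coefficients of $\h^{j-i}$ in the elements of $U_j\cap\h^{j-i}G$ include all of $R_i$. Theorem \ref{t:key}, with $e=j+1$ and $J=j+N$, therefore gives
\[
\sum_{i=0}^j\dim R_i\le\dim U_j\le k\,(j+N+1)\bigl(N(2j+N+1)\bigr)^{n-\ell}\binom{dj+\ell}\ell .
\]
Dividing by $j^{n+1}$ and letting $j\to\infty$, we get $\deg\Gamma\le(n+1)!\,(2N)^nk\,d^{\,\ell}$.

\smallskip
\emph{The second bound.} Let $Z'$ be a dominating component of $Z$ with fibres of dimension $\ell$, and let $p$ be general. Choose linearly independent vectors $\xi^1,\dots,\xi^\ell$ such that each $(p,\xi^i)$ is a general point of $Z'$. In the local coordinates \eqref{eq:gamma} attached to $(p,\xi^i)$, any $g\in R_j$ is a polynomial in $t$ of degree at most $j+(n-1)j=nj$, by the proof of Lemma \ref{l:lines}(b). So $g$ is killed by the power $nj+1$ of a holomorphic vector field whose value at $p$ is $\xi^i$. The lowest term of the Taylor series of $g$ at $p$ is then killed by $(\xi^i\cdot\partial)^{nj+1}$. By Euler's formula it is also killed by $p\cdot\partial$.

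The vectors $p,\xi^1,\dots,\xi^\ell$ are independent, since $\nabla f(p)$ annihilates the $\xi^i$ but not $p$. Complete them to a basis, and use the dual coordinates. Counting the possible lowest terms gives $\dim R_j\le(nj+1)^\ell(dj+1)^{n-\ell}$. Hence $\deg\Gamma\le n!\,n^\ell d^{\,n-\ell}$.
\end{proof}

Multiplying the two bounds gives (a) below, taking the smaller one gives (b), and (c) is the case $\ell=0$.

\begin{corollary}\label{c:inverse}
Let $V\subset\bP^n$ be a hypersurface of degree $d$ with $\pol(V)>0$.
\begin{enumerate}
\item[(a)] One has $d_i^{\,2}\le C_n^2\,\pol(V)\,d^{\,n}$ for all $i$.
\item[(b)] If $V$ is homaloidal, then $(\grad f)^{-1}$ has degree at most $C_nd^{\lfloor n/2\rfloor}$.
\item[(c)] If no line through a general point of $\bP^n$ meets $V$ at a single point, then $d_i\le C_n\pol(V)$ for all $i$.
\end{enumerate}
\end{corollary}

In particular, the complement of a reduced homaloidal hypersurface of degree greater than $C_n+1$ contains an affine line through its general point.

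\section{Lower bounds for the polar degree, and finiteness}\label{s:lower}

\subsection{The main inequality.}
The inequality \eqref{eq:main} is the case $\mu=1$ of the following result.

\begin{theorem}\label{t:main}
Let $V\subset\bP^n$ be a hypersurface of degree $d$ with $\pol(V)>0$. Let $1\le\mu\le d$ and $s\ge0$ be integers such that the points of $V$ of multiplicity greater than $\mu$ form a set of dimension at most $s$. Then
\[
\pol(V)\ \ge\ (n+2)^{-3n}\,(d/\mu)^{\,n-2s-1}.
\]
\end{theorem}

\begin{proof}
Put $r:=n-2s-1$. If $r\le0$ or $d\le n\mu$, the right hand side is at most 1. So we assume that $r\ge1$ and $d>n\mu$. Then $\ell\le s$, by Corollary \ref{c:ell}. Let
\[
a:=\lceil d/\mu\rceil-1,\qquad\alpha:=a/d<1/\mu,\qquad U:=\cJ(f^\alpha)\cap S_a .
\]

By (V2) we have $U\subset L_\kappa$, where $\kappa=a-(d-1)\alpha=\alpha<1$. Theorem \ref{t:key}, with $e=1$ and $J=N$, gives
\begin{equation}\label{eq:upper}
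\dim U\le k\,(n+2)^{2n+1}\binom{a+s}s .
\end{equation}

For a lower bound we use standard properties of multiplier ideals \cite[\S9.5]{Laz}. The ideal $\cJ(\bP^n,\alpha V)$ is trivial at the points where $V$ has multiplicity at most $\mu$, since $\alpha\mu<1$. Let $W\subset\bC^N$ be a general linear subspace of dimension $n-s$. Then $\bP(W)$ contains only such points. By generic restriction, the multiplier ideal of $\alpha V|_{\bP(W)}$ is trivial, so $|f|^{-2\alpha}$ is locally integrable on $W\setminus\{0\}$. If $g$ is a form of degree $a$ on $W$, then $|g|^2|f|^{-2\alpha}$ is homogeneous of degree zero, hence integrable near the origin as well. Thus $\cJ((f|_W)^\alpha)$ contains all forms of degree $a$ on $W$. By the restriction theorem, it is contained in the restriction of the homogeneous ideal $\cJ(f^\alpha)$. Therefore
\begin{equation}\label{eq:lower}
\dim U\ge\binom{a+n-s-1}{n-s-1}.
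\end{equation}

Comparing \eqref{eq:upper} with \eqref{eq:lower}, and using $a+1\ge d/\mu$, we obtain
\[
k\,(n+2)^{2n+1}\ \ge\prod_{i=s+1}^{n-s-1}\frac{a+i}i\ \ge\ \Bigl(\frac d{n\mu}\Bigr)^r .
\]
Since $r\le n-1$, the theorem follows.
\end{proof}

\begin{corollary}\label{c:noether}
A hypersurface $V\subset\bP^n$ of degree $d$ with $\pol(V)>0$ has multiplicity at least $(n+2)^{-3n}\,d/\pol(V)$ along a subvariety of dimension $\lfloor n/2\rfloor$.
\end{corollary}

\begin{proof}
Let $\mu$ be the largest multiplicity of $V$ along a subvariety of dimension $\lfloor n/2\rfloor$, so that $1\le\mu\le d$. Apply Theorem \ref{t:main} with $s=\lfloor n/2\rfloor-1$, for which $n-2s-1\ge1$.
\end{proof}

\subsection{The finiteness theorem.}
To bound $n$ as well as $d$, we need an estimate which is effective for small $d$. It comes from a trace computation, analogous to the symmetry of the spectrum at infinity of a tame polynomial \cite{Sab}.

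\begin{proposition}\label{p:dimension}
If $d\ge3$, $\dim\Sing V\le s$ and $n\ge2s+2$, where $s\ge0$, then $n<6\pol(V)+4s$.
\end{proposition}

\begin{proof}
Let $K$ be the fraction field of $A$, and let a subscript $K$ denote $K\otimes_A-$. The space $S_K=G_K/\h G_K$ has dimension $\delta:=(d-1)k$. Choose a basis adapted to the filtration induced by $L$, with jumps $\kappa_1,\dots,\kappa_\delta$, and lift it to elements $w_i\in G\cap L_{\kappa_i}$.

An element of $(G\cap L_\kappa)_K$ is a $K$-linear combination of the $w_i$ with $\kappa_i\le\kappa$, plus an element of $\h(G\cap L_{\kappa-1})_K$. By Lemma \ref{l:order}, $G\cap L_\kappa=0$ for $\kappa<-N$. It follows that the $w_i$ form a $K[\h]$-basis of $G_K$, and that the $\h^lw_i$ with $l\in\bZ$ and $l+\kappa_i\le\kappa$ form a $K$-basis of $(L_\kappa)_K$.

Write $\cE w_i=\sum_jB_{ji}w_j$ with $B_{ji}\in K[\h]$. Let $\tau_i$ be the coefficient of $\h$ in $B_{ii}$. We compute $\sum_i\tau_i$ in two ways.

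\smallskip
\emph{Step 1: $\sum_i\tau_i=\sum_i\kappa_i$.} By \eqref{eq:euler} and (V1), the $K$-linear operator $\h^{-1}\cE-\kappa$ is nilpotent on $(L_\kappa/L_{<\kappa})_K$. This space has as a basis the $\h^lw_i$ with $l+\kappa_i=\kappa$, and the corresponding diagonal entries are $l+\tau_i-\kappa=\tau_i-\kappa_i$. Their sum is zero. We add these relations over all classes of $\kappa$ modulo $\bZ$.

\smallskip
\emph{Step 2: $\sum_i\tau_i=-\delta N/2$.} Let $y$ be general, and put $\langle w\rangle_p:=\Phi_p(w)(0,\h)$ for $p\in P$. The square matrix $T:=(\langle w_i\rangle_p)_{p,i}$ is invertible modulo $\h$. By \eqref{eq:transform},
\[
T\,B(y)=\h^2\partial_\h T+\operatorname{diag}\bigl(\langle\cE1\rangle_p\bigr)\,T .
\]
So $\tr B(y)\equiv\sum_p\langle\cE1\rangle_p$ modulo $\h^2$. In $\bC[[x-p]]$ we may write
\[
f-y\cdot x=\text{const}+\sum_i(\partial_if-y_i)\,b_i,\qquad b_i=\tfrac12(x_i-p_i)+\text{higher terms}.
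\]
Then $\cE1=-f+\sum_ix_i\partial_if=\text{const}+\sum_i(\partial_if-y_i)(x_i-b_i)$. By \eqref{eq:transform} again, $\langle(\partial_if-y_i)w\rangle_p=-\h\langle\partial_iw\rangle_p$ for all $w$. Hence the coefficient of $\h$ in $\langle\cE1\rangle_p$ is $-N/2$.

\smallskip
\emph{Step 3: an upper bound for the $\kappa_i$.} Let $W\subset\bC^N$ be a general subspace of dimension $m:=n-s\ge2$. Then $f|_W$ has an isolated singularity. By (V4) and (V3), for $0\le a\le d-2$ the ideal $I^{(a+m)/d}(f)$ contains a non-zero form $g_a$ of degree $a$. By \eqref{eq:levels}, the space $g_aS_{k-1}$ lies in the image of $G\cap L_\kappa$ for
\[
\kappa=\frac{a+m}d-m+k-1\ \le\ k-m+\frac{m-2}3 .
\]
For general $y$, the form $g_a$ has no zero on $P$. Forms of degree $k-1$ take arbitrary values at $p_1,\dots,p_k$. So $g_aS_{k-1}$ restricts onto the space of functions $\varphi$ on $P$ with $\varphi(\zeta p)=\zeta^{a+k-1}\varphi(p)$. As $a$ varies we obtain all functions on $P$, hence these spaces span $S_K$. Therefore $\kappa_i\le k-m+(m-2)/3$ for all $i$.

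\smallskip
By Steps 1 and 2, the mean of the $\kappa_i$ is $-N/2$. Step 3 now yields $6k\ge4m+4-3N=n-4s+1$.
\end{proof}

Theorem \ref{t:main} with $\mu=1$ and Proposition \ref{p:dimension} together prove:

\begin{theorem}[Finiteness theorem]\label{t:finite}
Fix $s\ge0$ and $k\ge1$. There are only finitely many pairs $(n,d)$, with $n\ge2s+2$ and $d\ge3$, such that $\bP^n$ contains a hypersurface of degree $d$ with $\dim\Sing V\le s$ and $\pol(V)=k$. They satisfy
\[
n<6k+4s\qquad\text{and}\qquad d^{\,n-2s-1}\le(n+2)^{3n}\,k .
\]
\end{theorem}

\subsection{Optimality.}
Our examples are built from a triangular Cremona transformation like the one in \cite[Example 18]{Huh}.

\begin{example}[The exponent $n-2s-1$]\label{ex:sharp}
Let $d\ge3$, $s\ge0$, $r\ge0$ and $n=2s+1+r\ge2$. In the variables $z_0,\dots,z_s,v_0,\dots,v_s,u_1,\dots,u_r$, consider
\[
f=v_0^{d-2}\sum_{i=0}^sz_iv_i-\sum_{i=2}^sz_iv_{i-1}^{d-1}+v_s^d+\sum_{j=1}^ru_j^d .
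\]
If $\nabla f=0$, the derivatives in $z$ and in $v_s$ force $v=0$, and those in $u$ force $u=0$. Since $f\in(v,u)^2$, the singular locus is the linear space $\{v=u=0\}\simeq\bP^s$.

Let us solve $\nabla f=y$ for general $y$. The derivative in $z_0$ is $v_0^{d-1}$, which leaves $d-1$ choices for $v_0$. The derivatives in $z_1,\dots,z_s$ then determine $v_1,\dots,v_s$ in turn, and those in $v_s,\dots,v_0$ determine $z_s,\dots,z_0$. There are $(d-1)^r$ choices for $u$. So there are $(d-1)^{r+1}$ solutions, and
\[
\pol(V)=(d-1)^{n-2s-1}.
\]
\end{example}

\begin{example}[Homaloidal hypersurfaces]\label{ex:homaloidal}
For $r=0$ and $s\ge1$, the form $f$ of Example \ref{ex:sharp} is homaloidal in $\bP^{2s+1}$. So is $f+v_0^{d-2}w^2$ in $\bP^{2s+2}$, since the new variable $w$ is determined by $v_0$ and by the derivative $2v_0^{d-2}w$. The singular locus of the second form lies in $\{v=0\}\simeq\bP^{s+1}$.

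Thus for all $n\ge3$ and $d\ge3$ there is a homaloidal hypersurface of degree $d$ in $\bP^n$ with $\dim\Sing V\le\lfloor n/2\rfloor$. It is reduced, as $\lfloor n/2\rfloor\le n-2$. This shows that the range $n\ge2s+2$ in Theorem \ref{t:finite} and the dimension $\lfloor n/2\rfloor$ in Corollary \ref{c:noether} cannot be improved.

Finally let $n=2s+1$. On the chart of $\check\bP^n$ where the coordinate dual to $z_0$ equals 1, the inverse of $\grad f$ is given by polynomials, with $v_0=1$. The polynomial $v_i$ has degree $(d-1)^{i-1}$ for $i\ge1$, and $z_s$ has degree $(d-1)^s$. So the inverse has degree at least $(d-1)^{\lfloor n/2\rfloor}$, and the exponent in Corollary \ref{c:inverse}(b) is optimal for odd $n$. We do not know whether it is optimal for even $n\ge4$.
\end{example}

\end{document}
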